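\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\tC}{\widetilde{\mathscr{C}}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\De}{\mathfrak{D}}
\newcommand{\cc}{\mathfrak{c}}
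\newcommand{\one}{\mathbf{1}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\dM}{\mathsf{M}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Rre}{\mathrm{R}^{\mathrm{ren}}}
\newcommand{\Runi}{\mathrm{R}^{\mathrm{uni}}}
\newcommand{\Es}{\mathrm{E}^*}
\newcommand{\gmod}{\text{-}\mathrm{gmod}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\END}{END}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\wt}{wt}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Reconstruction of quiver Hecke categories]{Reconstruction of quiver Hecke categories\\ and cluster equivalences}
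\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the localized module categories of quiver Hecke algebras among rigid monoidal categories, in every symmetrizable Kac--Moody type. In symmetric type, we deduce that every cluster quasi-isomorphism between quantum unipotent cells is induced by a monoidal equivalence, even when the two Cartan matrices differ. In particular, the cluster modular group is realized by autoequivalences.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Quiver Hecke algebras turn questions on quantum groups into questions on monoidal categories. If $R$ is a quiver Hecke algebra of a symmetrizable Kac--Moody algebra $\g$, then the Grothendieck ring of $R\gmod$ is the quantum unipotent coordinate ring $A_q(\n)$ (\cite{KL09,KL11,Rou}). A Weyl group element $w$ determines a subcategory $\C_w$. Its localization $\tC_w$ is rigid and categorifies the quantum unipotent cell (\cite{loc1,loc2}). In the symmetric case, $K(\tC_w)$ is a quantum cluster algebra whose cluster monomials are classes of simple objects (\cite{GLS13,KKKO18}).

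One wants the symmetries of these rings to come from functors. Lusztig's braid symmetries were lifted geometrically by Kato (\cite{Kato14,Kato20}), and algebraically by Kashiwara--Kim--Oh--Park, first in finite type (\cite{refl}) and then in all symmetrizable types (\cite{KKOP25}). Murata obtained such functors independently and proved their braid relations (\cite{Mur}). Cluster theory provides many further symmetries, such as Fraser's braid operators on Grassmannians (\cite{Fr20}) and isomorphisms between cells of different Kac--Moody groups. Their effect on canonical bases is understood through Qin's work (\cite{Qin}), but to our knowledge there has been no general method of lifting them to functors.

Behind this lies a problem of uniqueness: to what extent is $\tC_w$ the only categorification of its Grothendieck ring? The duality functors of \cite{K3} map $R\gmod$ to other monoidal categories. Fujita and Naoi proved that they give equivalences with certain categories of modules over quantum affine algebras (\cite{Fu,Naoi}); there $\g$ is of finite type and the proofs use the structure of the target. Coherent sheaves give categorifications of another origin (\cite{CW}), and duality functors for Coulomb branches are studied in \cite{CV}.

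In this paper, we prove a reconstruction theorem for $\tC_w$, in the spirit of Kazhdan--Wenzl \cite{KW}, for arbitrary $\g$ and $w$. We then use it to lift all cluster symmetries in symmetric type.

\medskip
We now describe the results more precisely. Let $f_i\in A_q(\n)$ be the Chevalley generators and $D_i$ the frozen minors of $w$. Let $\T$ be a graded rigid abelian monoidal category of finite length with a weight decomposition. A \emph{$w$-realization} in $\T$ is an algebra homomorphism
\[\psi\colon A_q(\n)\longrightarrow K(\T)\]
which sends each $f_i$ to the class of a real simple object $K_i$ with an affinization $\hK_i$, and each $D_i$ to the class of an invertible object, with the $q$-commutation relations of the unipotent cell (Definition~\ref{def:real}). No relations between R-matrices and no exactness statement are assumed. We prove the following.
\begin{enumerate}[(A)]
\item Every $w$-realization is induced by an exact monoidal functor $\F\colon\tC_w\to\T$, for a suitable choice of the polynomials $Q_{i,j}$ defining $R$. This functor sends simple objects to simple objects (Theorem~\ref{th:exist}).
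\item If the weight decomposition of $\T$ is refined by central operators, which we call \emph{charges}, then $\F$ is fully faithful and its image is closed under subquotients (Theorem~\ref{th:full}). Hence $\T$ is equivalent to some $\tC_w$ if and only if it is generated by a $w$-realization with charges (Theorem~\ref{th:char}).
\end{enumerate}
For symmetric $\g$ and a base field of characteristic $0$, this has the following consequences.
\begin{enumerate}[(A)]\setcounter{enumi}{2}
\item Any such $\T$ which is a monoidal categorification of the quantum cluster algebra of $w$, and in which the cluster monomials have affinizations of degree $2$, receives an exact monoidal functor from some $\tC_w$ that is bijective on simple objects (Theorem~\ref{th:conv}). This is a converse to the main theorem of \cite{KKKO18}.
\item For symmetric quiver Hecke algebras $R$ and $R'$ of possibly different types, every cluster quasi-isomorphism $K(\tC_w)\to K(\tC'_{w'})$ lifts to a monoidal equivalence, after a change of grading. The lift is essentially unique. Up to regrading and isolated vertices of the Dynkin diagram, $\tC_w$ therefore depends only on the mutation class of its quiver, and the cluster modular group is realized by autoequivalences (Theorems~\ref{th:equiv} and~\ref{th:quasi}).
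\end{enumerate}
For instance, the category attached to the square of a Coxeter element of type $E_8$ is equivalent to a category of type $A_7\times A_1$ (Example~\ref{ex:E8}).

The outline of the proof of (A) is taken from \cite{KKOP25}: one builds a duality functor and shows that it passes to the localization. There, exactness and the equivalence are obtained by writing down an inverse functor, which is not available for an unknown target. We use three other arguments. The quantum Serre relations bound the degrees of the R-matrices in $\T$. An exact sequence of Kang--Kashiwara \cite{KK} computes the images of the frozen objects before exactness is known, and then rigidity forces exactness, as in \cite{Del}. Finally, a morphism outside the image of $\F$ would produce a module whose R-matrices have only small poles. We show that such a module lives over a semisimple cyclotomic quotient. The last step is a rational analogue of the use of transparent objects in modularization (\cite{Bru}).

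The existence of affinizations in $\T$ is a hypothesis, and we do not verify it for the geometric categories of \cite{CW,CV}. In (D), compositions of lifts are determined up to isomorphism and a bicharacter; higher coherence is not addressed.

Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:poles} relates poles of R-matrices to cyclotomic quotients. Statements (A) and (B) are proved in Sections~\ref{sec:functor} and~\ref{sec:full}, and statements (C) and (D) in Section~\ref{sec:cluster}.

\begin{convention}\hfill
\begin{enumerate}[(i)]
\item We fix a field $\kk$. Gradings take values in $\frac12\Z$, the shift functor is $q^{1/2}$, and $\A=\Z[q^{\pm1/2}]$. Functors are $\kk$-linear and commute with the shift.
\item A morphism $X\to Y$ of degree $d$ is a morphism $q^dX\to Y$. We write $\HOM$ and $\END$ for the sums over all degrees.
\item Functors and natural transformations are extended to pro-objects without change of notation.
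\end{enumerate}
\end{convention}

\section{Preliminaries}\label{sec:prelim}

\subsection{Tensor categories and affinizations}
Let $\Q$ be a lattice. By a \emph{tensor category} we mean a graded $\kk$-linear rigid abelian monoidal category $\T=\bigoplus_{\beta\in\Q}\T_\beta$, with $\T_\beta\otimes\T_\gamma\subset\T_{\beta+\gamma}$, such that all objects have finite length, $\one$ is simple, and $\END(S)=\kk$ for every simple $S$. Then the spaces $\HOM(X,Y)$ are finite-dimensional and $K(\T)$ is a free $\A$-module. The right and left duals are denoted by $\D$ and $\D^{-1}$. A simple object $X$ is \emph{real} if $X\otimes X$ is simple.

The following notions are from \cite{refl}. An \emph{affine object} of degree $d>0$ is a pro-object $\sX$ with a monomorphism $z\in\END(\sX)$ of degree $d$, such that $\sX/z\sX\in\T$ and $\sX=\varprojlim\sX/z^n\sX$. Morphisms of affine objects are $\kk[z]$-linear. Inverting $z$ in the spaces of morphisms gives the \emph{rational} morphisms. A rational morphism is \emph{regular} if it is a morphism. An \emph{affinization} of $X$ is an affine object $\sX$ with $\sX/z\sX\simeq X$, together with homogeneous rational isomorphisms
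\[\R_\sX(Y)\colon\sX\otimes Y\to Y\otimes\sX\]
that are natural in $Y\in\T$ and compatible with tensor products in $Y$. A real simple object with an affinization is called \emph{affreal}.

Affine objects form a rigid monoidal category under the tensor product $\otimes_z$ over $\kk[z]$. A morphism which is invertible modulo $z$ is invertible. Duals and $\otimes_z$-products of affinizations are affinizations (\cite[\S\S3, 5, 6]{refl}).

\begin{prop}[{\cite[\S\S6, 7]{refl}, see also \cite[\S2.3]{KKOP25}}]\label{prop:R}
Let $X$ and $Y$ be simple objects of a tensor category.
\begin{enumerate}[\rm(i)]
\item If one of them is affreal, then $\HOM(X\otimes Y,Y\otimes X)$ is spanned by a non-zero morphism $\mathbf r$, whose degree is denoted by $\La(X,Y)$. The image of $\mathbf r$ is simple, and exactly one composition factor of $X\otimes Y$ is a shift of it.
\item Let both be real, with affinizations $(\sX,z)$ and $(\sY,z')$. Then the $\kk[z,z']$-module $\HOM_{\kk[z,z']}(\sX\otimes\sY,\sY\otimes\sX)$ is freely generated by a lift $\Rre_{\sX,\sY}$ of $\mathbf r$. There is a homogeneous $f\in\kk[z^{\pm1}][[z']]$ with $f(z,0)\ne0$ such that $\Rre_{\sX,\sY}$ induces $f\cdot\R_\sX(\sY/z'^n\sY)$ for all $n$. Both composites of $\Rre_{\sX,\sY}$ and $\Rre_{\sY,\sX}$ are given by one homogeneous polynomial $\De(z,z')$. The morphisms $\Rre$ satisfy the Yang--Baxter equation.
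\item One can normalize $\Rre_{\sX,\sX}$ so that $\Rre_{\sX,\sX}-\id$ is divisible by $z\otimes1-1\otimes z$. Its square is then the identity.
\end{enumerate}
\end{prop}

We note two consequences. If $X$ is affreal, then $X^{\otimes m}$ is simple for all $m$, by induction and (i) applied to the identity of $X\otimes X^{\otimes(m-1)}$. In (ii), we have
\begin{equation}\label{eq:monic}
\De(z,0)\ne0\quad\text{and}\quad\De(0,z')\ne0.
\end{equation}
Indeed, at $z'=0$ the morphism $\Rre_{\sX,\sY}$ is a rational isomorphism and $\Rre_{\sY,\sX}$ is non-zero, and symmetrically at $z=0$.

The next lemma holds in $\T$ and also in $R\gmod$.

\begin{lem}\label{lem:coker}
Let $h\colon\sX\to\sY$ be a morphism of degree $d$ of affine objects which is a rational isomorphism. Then $\Coker h$ has finite length, and
\[(1-q^{\deg z})[\Coker h]=[\sY/z\sY]-q^d[\sX/z\sX].\]
\end{lem}
\begin{proof}
There is a morphism $h'$ with $h'h=z^m$ and $hh'=z^m$. Hence $h$ is a monomorphism and $\Coker h$ is a quotient of $\sY/z^m\sY$. Apply the snake lemma to the action of $z$ on $0\to q^d\sX\to\sY\to\Coker h\to0$.
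\end{proof}

\begin{df}
A \emph{charge} of degree $d$ on $\T$ is a series $\chi(u)=1+\sum_{r\ge1}\chi_ru^r$, where $\chi_r$ is a natural endomorphism of the identity functor of degree $rd$, such that $\chi(u)|_{X\otimes Y}=\chi(u)|_X\otimes\chi(u)|_Y$.
\end{df}

\subsection{Quiver Hecke algebras}
Let $\g$ have a finite index set $I$, simple roots $\al_i$, coroots $h_i$, fundamental weights $\La_i$ and root lattice $\Q$. Put $d_i=(\al_i,\al_i)/2\in\Z_{>0}$ and $q_i=q^{d_i}$. A \emph{quiver Hecke datum} is a family of polynomials $Q_{i,j}(u,v)=Q_{j,i}(v,u)$, for $i\ne j$, which are homogeneous of degree $-2(\al_i,\al_j)$ for $\deg u=2d_i$, $\deg v=2d_j$, and satisfy $Q_{i,j}(u,0)\ne0$. We put $Q_{i,i}=0$.

Let $R(\beta)$ be the associated quiver Hecke algebra, with generators $e(\nu)$, $x_a$, $\tau_a$ and the relations of \cite[\S2.1]{KKOP25}. We use the standard grading, in which $\deg x_ae(\nu)=2d_{\nu_a}$ and $\deg\tau_ae(\nu)=-(\al_{\nu_a},\al_{\nu_{a+1}})$. The intertwiners
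\[\varphi_ae(\nu)=\begin{cases}(\tau_a(x_a-x_{a+1})+1)e(\nu)&\text{if }\nu_a=\nu_{a+1},\\ \tau_ae(\nu)&\text{otherwise}\end{cases}\]
satisfy the braid relations, $\varphi_ax_b=x_{s_a(b)}\varphi_a$, and
\[\varphi_a^2e(\nu)=\bigl(Q_{\nu_a,\nu_{a+1}}(x_a,x_{a+1})+\delta_{\nu_a,\nu_{a+1}}\bigr)e(\nu).\]
They define the universal R-matrices $\Runi_{M,N}\colon M\circ N\to N\circ M$, which are natural and compatible with the convolution product $\circ$.

An $R(\beta)$-module has weight $-\beta$. Let $\ang i$ be the one-dimensional $R(\al_i)$-module, and $\ang i_z=R(\al_i)$ with $z=x_1$. The idempotent $e(*,i)$ is the sum of the $e(\nu)$ whose last letter is $i$, and $\Es_iM=e(*,i)M$. We shall often use the following fact:
\begin{equation}\label{eq:cover}
\parbox{0.8\textwidth}{every $M\in R\gmod$ is a quotient of a finite sum of shifts of convolution products of modules $\ang j_z/z^n\ang j_z$.}
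\end{equation}
The ring $K(R\gmod)=A_q(\n)$ does not depend on the datum and is commutative at $q=1$. The elements $f_i=[\ang i]$ satisfy the quantum Serre relations and generate it over the fraction field of $\A$.

For $\la\in\sum_i\Z_{\ge0}\La_i$, the cyclotomic quotient $R^\la(\beta)$ is defined by the relations $x_n^{\ang{h_i,\la}}e(*,i)=0$ on the last strand. For an $R^\la$-module $M$, let $F_i^\la M$ be the largest quotient of $\ang i_z\circ M$ which is an $R^\la$-module. By the categorification theorem of \cite{KK}, $R^\la(\la-w\la)$ is a matrix algebra over $\kk$ for each Weyl group element $w$. Its simple module is the determinantial module $\dM(w\la,\la)$, and some $F^\la_{i_1}\cdots F^\la_{i_r}\one$ is a non-zero sum of shifts of it. The class of $\dM(w\la,\la)$ is a unipotent quantum minor, independent of the datum. Up to shift, $\dM(w\la,\la)\circ\dM(w\mu,\mu)\simeq\dM(w(\la+\mu),\la+\mu)$ (\cite{KKOP18}).

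\subsection{Localizations}
Fix $w$. Let $\C_w\subset R\gmod$ be the monoidal subcategory with Grothendieck ring $A_q(\n(w))$ (\cite{KKOP18}). After shrinking $I$, \emph{we assume throughout that every $s_i$ occurs in $w$}. Put $C_\la=\dM(w\la,\la)$, $C_i=C_{\La_i}$ and $D_i=[C_i]$.

\begin{thm}[{\cite[\S\S2, 4, 5]{loc1}, \cite{loc2}, \cite[\S8]{refl}}]\label{th:loc}\hfill
\begin{enumerate}[\rm(i)]
\item There are morphisms $\R_{C_\la}(M)\colon C_\la\circ M\to M\circ C_\la$, natural in $M\in R\gmod$ and compatible with convolution. They are isomorphisms for $M\in\C_w$, and $\R_{C_\la}(\ang j)\ne0$. Up to a scalar, $\R_{C_i}(\ang j_z)$ is $\Runi_{C_i,\ang j_z}$ divided by the largest possible power of $z$.
\item There are a tensor category $\tC_w$ and an exact monoidal functor $\Phi\colon R\gmod\to\tC_w$ which inverts the objects $C_i$ and the morphisms $\R_{C_i}(M)$. Every weight-preserving monoidal functor that inverts them factors through $\Phi$, uniquely up to a unique isomorphism.
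\item Every object of $\tC_w$ is isomorphic to $\Phi(M)\otimes\Phi(C_\la)^{-1}$ with $M\in\C_w$, and $M$ can be taken simple if the object is simple. Every morphism is isomorphic to $\Phi(h)\otimes\Phi(C_\la)^{-1}$ for a morphism $h$ of $R\gmod$. We have $\Phi(M)=0$ if and only if $\R_{C_\la}(M)=0$ for some $\la$. The ring $K(\tC_w)$ is the localization of $A_q(\n(w))$ at the $D_i$.
\item The object $\Phi(\ang i)$ is simple, with left dual $\Phi(C_i)^{-1}\otimes\Phi(\Es_iC_i)$.
\item The functor $\Phi$ sends an affinization given by $\Runi$ to an affinization.
\end{enumerate}
\end{thm}

The central series
\begin{equation}\label{eq:charge}
\chi_j(u)=\sum_\nu\prod_{a\,:\,\nu_a=j}(1-x_au)\,e(\nu)
\end{equation}
is multiplicative for convolution and acts by $1$ on simple modules. It therefore defines a charge of degree $2d_j$ on $\tC_w$, which acts on $\Phi(M)\otimes\Phi(C_\la)^{-1}$ through $M$.

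\section{Poles of R-matrices and cyclotomic quotients}\label{sec:poles}

Fix $i\in I$ and $M\in R(\beta)\gmod$, and let $n$ be the height of $\beta$. The central polynomial $\pi(z)=\sum_\nu\prod_{\nu_a=i}(z-x_a)e(\nu)$ is invertible on $M[z^{\pm1}]$, because the $x_a$ are nilpotent. Define the rational morphism
\[\rho_i(M)=\Runi_{M,\ang i_z}\cdot\pi(z)^{-1}\colon\ M\circ\ang i_z\longrightarrow\ang i_z\circ M.\]
It is natural in $M$, compatible with convolution, and of degree $-(\al_i,\beta)$. It is a rational isomorphism. Indeed, the composites of $\Runi_{M,\ang i_z}$ and $\Runi_{\ang i_z,M}$ are given by $\sum_\nu\prod_{\nu_a\ne i}Q_{i,\nu_a}(z,x_a)e(\nu)$, which is a non-zero monomial in $z$ plus a nilpotent operator.

\begin{lem}\label{lem:pole}
For $N\ge0$, the morphism $z^N\rho_i(M)$ is regular if and only if $x_n^Ne(*,i)M=0$. In that case it sends $u\boxtimes1$ to $x_{n+1}^N\tau_n\cdots\tau_1(1\boxtimes u)$.
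\end{lem}
\begin{proof}
We use the decomposition
\begin{equation}\label{eq:shuffle}
\ang i_z\circ M=\bigoplus_{b=0}^n\tau_b\cdots\tau_1(\kk[z]\boxtimes M).
\end{equation}
For $u\in e(\nu)M[z^{\pm1}]$ and $0\le m\le n$, put
\[v_m(u)=\varphi_m\cdots\varphi_1\Bigl(1\boxtimes\prod_{a\le m,\ \nu_a=i}(z-x_a)^{-1}u\Bigr),\]
so that $\rho_i(M)(u\boxtimes1)=v_n(u)$. We have $x_mv_{m-1}(u)=zv_{m-1}(u)$ and $x_{m+1}v_{m-1}(u)=v_{m-1}(x_mu)$. The definition of $\varphi_m$ thus gives
\[v_m(u)=\tau_mv_{m-1}(u)+\delta_{\nu_m,i}\,v_{m-1}\bigl((z-x_m)^{-1}u\bigr).\]
Since $\tau_bv_{a-1}(u)=v_{a-1}(\tau_{b-1}u)$ for $b>a$, iteration yields
\begin{equation}\label{eq:vm}
v_m(u)=\tau_m\cdots\tau_1(1\boxtimes u)+\sum_{a\le m,\ \nu_a=i}v_{a-1}\bigl(\tau_{m-1}\cdots\tau_a(z-x_a)^{-1}u\bigr).
\end{equation}
By induction, $v_m(u)$ has no component with $b>m$ in \eqref{eq:shuffle}, and its component with $b=m$ is $u$.

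Let $u\in e(\nu)M$ with $\nu_n=i$. By \eqref{eq:vm}, the component of $v_n(u)$ with $b=n-1$ is $(z-x_n)^{-1}u=\sum_{k\ge0}z^{-k-1}x_n^ku$. If $z^N\rho_i(M)$ is regular, it follows that $x_n^Nu=0$.

Conversely, assume that $x_n^Ne(*,i)M=0$, and take $m=n$ in \eqref{eq:vm}. Each argument $u'$ of $v_{a-1}$ in the sum lies in $e(*,i)M[z^{\pm1}]$, so $x_{n+1}^Nv_{a-1}(u')=v_{a-1}(x_n^Nu')=0$. As $x_{n+1}v_n(u)=zv_n(u)$, multiplying \eqref{eq:vm} by $x_{n+1}^N$ gives the stated formula.
\end{proof}

The first part of the following corollary is the exact sequence of \cite[\S4]{KK}.

\begin{coro}\label{cor:KK}\hfill
\begin{enumerate}[\rm(i)]
\item If $M$ is an $R^\la$-module, then $z^{\ang{h_i,\la}}\rho_i(M)$ is regular with cokernel $F_i^\la M$.
\item The morphism $\R_{C_j}(\ang i_z)$ is a rational isomorphism of degree $(w\La_j+\La_j,\al_i)$.
\end{enumerate}
\end{coro}
\begin{proof}
(i) The cyclotomic relations kill the summands of \eqref{eq:shuffle} with $b<n$. By Lemma~\ref{lem:pole}, they map the summand with $b=n$ onto a generating subspace of the image.

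(ii) The $R^{\La_j}$-module $C_j$ has positive height. By Lemma~\ref{lem:pole} and \eqref{eq:vm}, the least integer $N$ for which $z^N\rho_i(C_j)$ is regular is $\delta_{i,j}$. Since $\pi(z)$ acts on $C_j$ by a power of $z$, the morphism in question is a scalar multiple of $z^{\delta_{i,j}}\rho_i(C_j)$. Its degree is $2(\al_i,\La_j)-(\al_i,\La_j-w\La_j)$.
\end{proof}

\begin{lem}\label{lem:survive}
Let $M\in\C_w$ and let $N$ be a non-zero submodule of $\ang i\circ M$. Then $\Phi(N)\ne0$.
\end{lem}
\begin{proof}
Otherwise $\R_C(N)=0$ for some $C=C_\la$. Since $\R_C(M)$ is invertible, this means that $C\circ N\subset Y\circ M$ inside $C\circ\ang i\circ M$, where $Y=\Ker\R_C(\ang i)$. By quasi-rigidity of $R\gmod$ (\cite[Lemma 3.10]{KKKO15}), there is a submodule $L\subset\ang i$ with $N\subset L\circ M$ and $C\circ L\subset Y$. The first inclusion forces $L=\ang i$, and the second contradicts $\R_C(\ang i)\ne0$.
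\end{proof}

\section{Duality functors on localized categories}\label{sec:functor}

Let $\T$ be a tensor category whose weights lie in the root lattice $\Q$.

\begin{df}\label{def:real}
A \emph{$w$-realization} in $\T$ consists of an $\A$-algebra homomorphism $\psi\colon A_q(\n)\to K(\T)$ and affinizations $(\hK_i,z_i)$ of degree $2d_i$ of real simple objects $K_i\in\T_{-\al_i}$, such that
\begin{enumerate}[(a)]
\item $\psi(f_i)=[K_i]$,
\item $\psi(D_i)$ is the class of an invertible object, and
\[\psi(f_j)\psi(D_i)=q^{(w\La_i+\La_i,\al_j)}\psi(D_i)\psi(f_j)\quad\text{for all } i,j\in I.\]
\end{enumerate}
The realization is \emph{charged} if, for each $j$, there is a charge $\chi_j$ of degree $2d_j$ on $\T$ which acts on $\hK_i$ by $1-\delta_{i,j}z_iu$ for every $i$.

The \emph{subcategory generated} by the realization is the smallest full subcategory that contains the objects $\hK_i/z_i^n\hK_i$ and the inverses of the objects in (b), and is closed under shifts, finite sums, tensor products and subquotients.
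\end{df}

Fix a $w$-realization for the rest of this section.

\begin{lem}\label{lem:Serre}
For $i\ne j$, the number $e_{i,j}=-(\al_i,\al_j)-\La(K_i,K_j)$ belongs to $2d_i\Z_{\ge0}\cap2d_j\Z_{\ge0}$.
\end{lem}
\begin{proof}
Put $\ell=\La(K_i,K_j)$, $m=1-\ang{h_i,\al_j}$ and $X_b=K_i^{\otimes(m-b)}\otimes K_j\otimes K_i^{\otimes b}$. The morphism $\mathbf r\colon K_i\otimes K_j\to K_j\otimes K_i$ gives a chain
\[X_0\to q^{-\ell}X_1\to\cdots\to q^{-m\ell}X_m.\]
Its composite is non-zero by rigidity, because $K_j$ is simple (see \cite[\S2.3]{KKOP25}). By Proposition~\ref{prop:R}(i), the image $H$ is simple, and exactly one composition factor of $X_0$ is a shift of $H$. The classes $[X_b]$ coincide at $q=1$, so the same holds for every $X_b$. The chain shows that this factor of $X_b$ is $q^{b\ell}H$.

The coefficient of $[H]$ in the image under $\psi$ of the quantum Serre relation is therefore
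\[0=\sum_{b=0}^m(-1)^b\begin{bmatrix}m\\ b\end{bmatrix}_{q_i}q^{b\ell}=\prod_{r=0}^{m-1}\bigl(1-q_i^{2r-m+1}q^{\ell}\bigr).\]
Hence $\ell=d_i(m-1-2r)$ for some $r\ge0$, that is, $e_{i,j}=2d_ir$. The same argument, starting from $K_i\otimes K_j^{\otimes m'}$ with $m'=1-\ang{h_j,\al_i}$, gives $e_{i,j}\in2d_j\Z_{\ge0}$.
\end{proof}

By the lemma, we can choose homogeneous polynomials $g_{i,j}(u,v)$ of degree $e_{i,j}$, with $\deg u=2d_i$ and $\deg v=2d_j$, such that $g_{i,j}(u,0)\ne0$ and $g_{i,j}(0,v)\ne0$. Let $\De_{i,j}$ be the polynomial of Proposition~\ref{prop:R}(ii) for $(\hK_i,\hK_j)$. For $i\ne j$, put
\begin{equation}\label{eq:datum}
r_{i,j}=g_{i,j}(z_i,z_j)\Rre_{\hK_i,\hK_j},\qquad Q_{i,j}(u,v)=g_{i,j}(u,v)\,g_{j,i}(v,u)\,\De_{i,j}(u,v).
\end{equation}
Let $r_{i,i}=\Rre_{\hK_i,\hK_i}$, normalized as in Proposition~\ref{prop:R}(iii). By \eqref{eq:monic}, the $Q_{i,j}$ form a quiver Hecke datum. Let $R$ be its quiver Hecke algebra.

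\begin{prop}\label{prop:SW}
There is a right exact monoidal functor $\Psi$ from finitely generated graded $R$-modules to pro-objects of $\T$ such that
\[\Psi(\ang i_z)\simeq\hK_i,\qquad\Psi\bigl(\Runi_{\ang i_z,\ang j_{z'}}\bigr)=r_{i,j}.\]
It is determined up to isomorphism by these properties, and it sends $R\gmod$ to $\T$.
\end{prop}
\begin{proof}
This is the construction of \cite{K3} and \cite[Proposition 7.6]{refl}, with $r_{i,j}$ in place of the renormalized R-matrices. We recall why it applies. On $\hK^\beta=\bigoplus_\nu\hK_{\nu_1}\otimes\cdots\otimes\hK_{\nu_n}$, let $x_a$ act by the parameter of the $a$-th factor, and $\varphi_a$ by $r_{\nu_a,\nu_{a+1}}$. These operators have the right degrees and satisfy the relations of the intertwiners, since scalar factors do not affect the Yang--Baxter equation. For $\nu_a=\nu_{a+1}$, the operator $\tau_a$ is defined by Proposition~\ref{prop:R}(iii).

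Each defining relation of $R(\beta)$, multiplied by a suitable non-zero polynomial in the $x_a$, follows from the relations of the intertwiners. Non-zero polynomials act by monomorphisms, so $\hK^\beta$ is a right $R(\beta)$-module. Put $\Psi(M)=\hK^\beta\otimes_{R(\beta)}M$. The remaining assertions follow as in \emph{loc.\ cit.}
\end{proof}

At this point $\Psi$ is not known to be exact, so it need not act on Grothendieck groups.

\begin{lem}\label{lem:frozen}
The objects $\Psi(C_i)$ are invertible, and $\Psi(\R_{C_i}(M))$ is an isomorphism for every $M\in R\gmod$.
\end{lem}
\begin{proof}
Call $M$ \emph{good} if $[\Psi(M)]=\psi([M])$. The unit object is good. Let $M$ be a good $R^\la$-module, and let $h=z^{\ang{h_j,\la}}\rho_j(M)$, of degree $d$. Then $\Psi(h)\colon\Psi(M)\otimes\hK_j\to\hK_j\otimes\Psi(M)$ is a rational isomorphism of affine objects. By Corollary~\ref{cor:KK}(i) and right exactness, its cokernel is $\Psi(F_j^\la M)$. Lemma~\ref{lem:coker}, applied to $\Psi(h)$ and to $h$, gives
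\[(1-q_j^2)[\Psi(F_j^\la M)]=\psi\bigl(f_j[M]-q^d[M]f_j\bigr)=(1-q_j^2)\,\psi([F_j^\la M]).\]
As $K(\T)$ is torsion-free, $F_j^\la M$ is good. Hence a non-zero sum of shifts of $C_i$ is good, and so is $C_i$. By (b), $\Psi(C_i)$ has the class of an invertible object. That object is simple, so it is isomorphic to $\Psi(C_i)$.

By Corollary~\ref{cor:KK}(ii), $\Psi(\R_{C_i}(\ang j_z))$ is a rational isomorphism of degree $(w\La_i+\La_i,\al_j)$. Lemma~\ref{lem:coker} and (b) show that its cokernel vanishes, so it is an isomorphism. Thus $\Psi(\R_{C_i}(M))$ is an isomorphism for $M=\ang j_z/z^n\ang j_z$, and then for sums of convolution products of these. By \eqref{eq:cover}, every $M$ is the cokernel of a morphism between two such sums, and right exactness completes the proof.
\end{proof}

\begin{thm}\label{th:exist}
For the datum \eqref{eq:datum}, there is an exact faithful monoidal functor $\F\colon\tC_w\to\T$ with $\F\Phi\simeq\Psi$ and $K(\F)K(\Phi)=\psi$. It sends simple objects to simple objects.
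\end{thm}
\begin{proof}
The monoidal functor $\F$ exists by Lemma~\ref{lem:frozen} and Theorem~\ref{th:loc}(ii). It preserves cokernels, by the description of morphisms in Theorem~\ref{th:loc}(iii) and the right exactness of $\Psi$. A monoidal functor commutes with duals, and $\Ker h=\D^{-1}\Coker(\D h)$. Hence $\F$ is exact. For $X\ne0$ the coevaluation of $X$ is a monomorphism, so $\F(X)\ne0$. Thus $\F$ is faithful. The homomorphisms $K(\F)K(\Phi)$ and $\psi$ agree on the $f_i$, so they are equal.

A simple $R$-module $L$ of positive height is, up to shift, the image of an R-matrix $\ang i\circ L'\to L'\circ\ang i$ with $L'$ simple (\cite{KKKO15}). By exactness, Proposition~\ref{prop:R}(i) and induction on the height, $\Psi(L)$ is simple or zero. The last assertion now follows from Theorem~\ref{th:loc}(iii) and faithfulness.
\end{proof}

\section{Reconstruction of $\tC_w$}\label{sec:full}

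We keep the notation of Section~\ref{sec:functor}, and assume that the realization is charged. The role of the charges is to make $\Psi(\rho_i)$ natural with respect to \emph{all} morphisms of $\T$.

\begin{lem}\label{lem:nat}
Let $i\in I$, let $M,M'\in R\gmod$, and let $p\colon\Psi(M)\to\Psi(M')$ be a homogeneous morphism in $\T$. Then, as rational morphisms,
\[(\hK_i\otimes p)\cdot\Psi(\rho_i(M))=\Psi(\rho_i(M'))\cdot(p\otimes\hK_i).\]
\end{lem}
\begin{proof}
Write $z=z_i$. It suffices to construct rational morphisms $\mathrm S(Y)\colon Y\otimes\hK_i\to\hK_i\otimes Y$, natural in $Y\in\T$, with $\mathrm S(\Psi(M))=\Psi(\rho_i(M))$ for all $M$.

Let $M_{j,n}=\ang j_{z'}/z'^n\ang j_{z'}$. By Propositions~\ref{prop:R}(ii) and~\ref{prop:SW} and by \eqref{eq:monic}, we have
\[\Psi(\rho_i(M_{j,n}))=c_jz^{m_j}G_j(z,z')\cdot\R_{\hK_i}(\Psi(M_{j,n}))^{-1}.\]
Here $c_j\in\kk^\times$, $m_j\in\Z$, and $G_j\in1+z'\kk[z^{\pm1}][[z']]$ is homogeneous of degree $0$; none of them depends on $n$.

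Let the ring of symmetric functions in variables $y_1,y_2,\dots$ act on the identity functor of $\T$ by sending $\prod_a(1-y_au)$ to $\chi_j(u)$. This action is compatible with the coproduct. On $\Psi(M_{l,n})$ it is evaluation at $(z',0,0,\dots)$ if $l=j$, and at $(0,0,\dots)$ otherwise. The product $\prod_aG_j(z,y_a)$ is a group-like series in $z^{-1}$ with symmetric functions as coefficients. It therefore defines an operator $\mathrm G_j(Y)\in\END(Y)[z^{-1}]$ which is natural in $Y$ and multiplicative for tensor products. The sum is finite because $\END(Y)$ is finite-dimensional.

For $Y$ of weight $-\sum_jn_j\al_j$, put
\[\mathrm S(Y)=\R_{\hK_i}(Y)^{-1}\cdot\prod_j(c_jz^{m_j})^{n_j}\,\mathrm G_j(Y).\]
This is natural and compatible with tensor products. It agrees with $\Psi(\rho_i(M))$ for $M=M_{j,n}$, hence for all $M$ by \eqref{eq:cover}.
\end{proof}

\begin{thm}\label{th:full}
The functor $\F$ is fully faithful. Its essential image is the subcategory generated by the realization. In particular, the image is closed under subquotients.
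\end{thm}
\begin{proof}
By rigidity, fullness will follow once we show that every homogeneous morphism $p\colon\F(X)\to\one$ comes from $\tC_w$. We may assume that $X$ has weight $0$. There is a largest subobject $X_0\subset X$ such that $p$ vanishes on $\F(X_0)$. Replacing $X$ with $X/X_0$, we may assume that $X_0=0$. We claim that $X$ is then a sum of shifts of $\one$. This is enough, as $\F$ is full on such objects.

Write $X=\Phi(M)\otimes\Phi(C_\la)^{-1}$ with $M\in\C_w$ of weight $w\la-\la$, and regard $p$ as a morphism $\Psi(M)\to\Psi(C_\la)$. Our assumption becomes
\begin{equation}\label{eq:nondeg}
p\cdot\F(h)\ne0\quad\text{for every non-zero morphism $h$ with target $\Phi(M)$.}
\end{equation}

Fix $i$ and put $N_0=\ang{h_i,\la}$. Let $N\ge N_0$ be minimal such that $z^N\rho_i(M)$ is regular, and suppose that $N>N_0$. Then the specialization
\[r=z^N\rho_i(M)|_{z=0}\colon\ M\circ\ang i\to\ang i\circ M\]
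is non-zero, and $\Phi(r)\ne0$ by Lemma~\ref{lem:survive}. On the other hand, $z^{N_0}\rho_i(C_\la)$ is regular by Corollary~\ref{cor:KK}(i), and Lemma~\ref{lem:nat} gives
\[(\hK_i\otimes p)\cdot\Psi\bigl(z^N\rho_i(M)\bigr)=z^{N-N_0}\,\Psi\bigl(z^{N_0}\rho_i(C_\la)\bigr)\cdot(p\otimes\hK_i).\]
Setting $z=0$, we obtain $(K_i\otimes p)\cdot\Psi(r)=0$. Let
\[h\colon\D^{-1}\Phi(\ang i)\otimes\Phi(M\circ\ang i)\to\Phi(M)\]
be the morphism adjoint to $\Phi(r)$. Then $h\ne0$, while $p\cdot\F(h)$ is adjoint to $(K_i\otimes p)\cdot\Psi(r)=0$. This contradicts \eqref{eq:nondeg}.

Hence $z^{\ang{h_i,\la}}\rho_i(M)$ is regular for every $i$. By Lemma~\ref{lem:pole}, $M$ is a module over the matrix algebra $R^\la(\la-w\la)$. So $M$ is a sum of shifts of $C_\la$, which proves the claim.

Next, let $Y$ be a non-zero subobject of $\F(X)$, for any $X$. A simple subobject of $Y$ is a composition factor of $\F(X)$, so it is isomorphic to $\F(L)$ with $L$ simple. By fullness it comes from a subobject $L\subset X$. Passing to $X/L$ and using induction on the length, we see that $Y$ comes from a subobject of $X$. Thus the image is closed under subquotients. Its description follows from \eqref{eq:cover} and Theorem~\ref{th:loc}(iii).
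\end{proof}

We can now state the characterization of $\tC_w$.

\begin{thm}\label{th:char}
Let $\g$ be any symmetrizable Kac--Moody algebra. A tensor category $\T$ admits a weight-preserving monoidal equivalence with $\tC_w$, for some quiver Hecke datum, if and only if $\T$ is generated by a charged $w$-realization.
\end{thm}
\begin{proof}
Sufficiency follows from Theorems~\ref{th:exist} and~\ref{th:full}. Conversely, $K(\Phi)$ and the objects $\Phi(\ang i_z)$ form a $w$-realization in $\tC_w$, by Theorem~\ref{th:loc} and Corollary~\ref{cor:KK}(ii). It is charged by \eqref{eq:charge}, and it generates $\tC_w$ by \eqref{eq:cover}.
\end{proof}

\section{Cluster equivalences}\label{sec:cluster}

In this section $\kk$ has characteristic $0$ and the Cartan matrix $(a_{i,j})$ is symmetric, with $d_i=1$. Unless stated otherwise, $R$ is \emph{symmetric}, that is, $Q_{i,j}\in\kk^\times(u-v)^{-a_{i,j}}$.

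Choose a reduced expression $w=s_{i_1}\cdots s_{i_l}$, and put $w_k=s_{i_1}\cdots s_{i_k}$. Let $k^+$ be the next position after $k$ with the same letter. By \cite{GLS13} and \cite[Theorem 11.2.3]{KKKO18}, $K(\tC_w)$ is a quantum cluster algebra with inverted frozen variables $D_i$. Its initial variables are the classes of $\dM(w_k\La_{i_k},\La_{i_k})$, suitably normalized, and \emph{every cluster monomial is the class of a simple object}. Cluster monomials may contain negative powers of the frozen variables. In the initial quiver, the positions carrying a fixed letter span a linearly oriented quiver of type $A$. The column of an exchangeable index $k$ has entry $\pm1$ in the row $k^+$, and $0$ in all later rows.

\subsection{Spectral shift}
For an $R$-module $M$, let $M_z=\kk[z]\otimes M$, with $x_a$ acting by $x_a+z$ and $\deg z=2$. This is defined because $R$ is symmetric. For $M=\ang i$, it is the module $\ang i_z$ used above.

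\begin{lem}\label{lem:shift}\hfill
\begin{enumerate}[\rm(i)]
\item There is an exact monoidal functor $X\mapsto X_z$ from $\tC_w$ to its affine objects, with $\Phi(M)_z\simeq\Phi(M_z)$ and $X_z/zX_z\simeq X$. There are isomorphisms $(X_z)_t\simeq\kk[t]\otimes X_z$, equal to the identity modulo $t$, which carry the endomorphism $z$ to $z-t$.
\item For simple $X$, the object $X_z$ is an affinization of $X$.
\item For each $h\in\Hom(\Q,\Z)$, there is a charge of degree $2$ which acts on $X_z$ by $(1-zu)^{h(\wt X)}$ for every simple $X$.
\item For real simple $X$ and $Y$, the isomorphisms in {\rm(i)} carry $(\Rre_{X_z,Y_{z'}})_t$ to $1\otimes\Rre_{X_z,Y_{z'}}$. Moreover, $\De(z,z')$ is a scalar multiple of a power of $z-z'$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The functor $M\mapsto\Phi(M_z)$ is monoidal for $\otimes_z$. It inverts the $C_i$ and the $\R_{C_i}(M)$, because it does so modulo $z$. It therefore factors through $\tC_w$, and the resulting functor is exact by Theorem~\ref{th:loc}(iii). The stated isomorphisms hold monoidally on $R\gmod$, so they extend by Theorem~\ref{th:loc}(ii).

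(ii) For a simple module $M$, the pair $(M_z,\Runi)$ is an affinization. Apply Theorem~\ref{th:loc}(v) to $M_z$ and $(C_\la)_z$, and then take a dual and a $\otimes_z$-product.

(iii) Let $M$ be simple of weight $-\sum_jn_j\al_j$. The charge \eqref{eq:charge} acts on $M_z$ by $(1-zu)^{n_j}$. By multiplicativity, this formula holds for every simple object of $\tC_w$. Take a product of integer powers of the $\chi_j$.

(iv) The morphism $(\Rre_{X_z,Y_{z'}})_t$ becomes a $\kk[z,z',t]$-linear morphism of degree $\La(X,Y)$. By Proposition~\ref{prop:R}(ii), it is a scalar multiple of $1\otimes\Rre_{X_z,Y_{z'}}$, and setting $t=0$ shows that the scalar is $1$. Hence $\De(z-t,z'-t)=\De(z,z')$. As $\De$ is homogeneous, the last assertion follows.
\end{proof}

\subsection{Monoidal categorifications}

\begin{lem}\label{lem:reach}
Up to a power of $q^{1/2}$, the class of $\D^{-1}\Phi(\ang i)$ is a cluster monomial.
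\end{lem}
\begin{proof}
By Theorem~\ref{th:loc}(iv), it is enough to treat $\Phi(\Es_iC_i)$. Cluster monomials are simple classes, so we may work at $q=1$. There $A_q(\n)$ is a domain, and $\Es_i$ induces a locally nilpotent derivation $\partial$. The degree $\deg_\partial y=\max\{m\mid\partial^my\ne0\}$ is additive on products. The initial variable $y_k$ is the minor $\Delta_{w_k\La_{i_k},\La_{i_k}}$. We have $\deg_\partial y_k=1$ if $i_k=i$, and $\deg_\partial y_k=0$ otherwise.

Let $k_1<\dots<k_m$ be the positions of the letter $i$, so that $y_{k_m}=D_i$. The element $v=w_{k_1-1}$ does not involve $s_i$. For the subalgebra of $\g$ with index set $I\setminus\{i\}$, the vector of weight $s_i\La_i$ in $V(\La_i)$ is a highest weight vector of weight $-\sum_{j\ne i}a_{j,i}\La_j$. Hence
\[\partial y_{k_1}=\Delta_{vs_i\La_i,s_i\La_i}=\prod_{j\ne i}\Delta_{v\La_j,\La_j}^{-a_{j,i}},\]
which is a monomial in the variables $y_k$ with $i_k\ne i$.

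Mutate successively at $k_1,\dots,k_{m-1}$, and call the new variables $y'_{k_r}$. Each step is a mutation at a sink or a source of the subquiver of type $A$ on $\{k_1,\dots,k_m\}$. The exchange relations therefore have the form
\[y_{k_r}y'_{k_r}=y_{k_{r+1}}U_r+V_r,\]
where $U_r$ and $V_r$ are monomials in $y'_{k_{r-1}}$ and the $y_k$ with $i_k\ne i$. By induction on $r$, $\partial$ kills $U_r$ and $V_r$. Comparing degrees gives $\partial y'_{k_r}=0$, and so $(\partial y_{k_r})\,y'_{k_r}=(\partial y_{k_{r+1}})\,U_r$.

It follows that the class of $\Phi(\Es_iC_i)$, which is the image of $\partial y_{k_m}$, is a Laurent monomial in the final seed. It also lies in the cluster algebra. Its exponent at an exchangeable index $k$ is non-negative, since otherwise it would not be a Laurent polynomial after mutation at $k$. So it is a cluster monomial.
\end{proof}

Duality induces ring anti-automorphisms of Grothendieck rings which invert $q$. Let $\T$ be a tensor category, and let $\phi\colon K(\tC_w)\to K(\T)$ be a weight-preserving $\A$-algebra isomorphism which sends cluster monomials to classes of simple objects. Put
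\begin{equation}\label{eq:psi}
\psi=\D\,\phi\,\D^{-1}\,K(\Phi)\colon\ A_q(\n)\to K(\T).
\end{equation}
Powers of cluster monomials are cluster monomials. So, by Lemma~\ref{lem:reach}, $\psi(f_i)=[K_i]$, where $K_i$ is the dual of a real simple object representing a cluster monomial, up to shift. The elements $\phi(D_i^{\pm1})$ are mutually inverse simple classes, so they are classes of invertible objects. The relations in Definition~\ref{def:real}(b) hold because they hold in $K(\tC_w)$. Thus \emph{any affinizations of degree $2$ of the $K_i$ make $\psi$ a $w$-realization}.

\begin{thm}\label{th:conv}
In this situation, assume that the simple objects of $\T$ representing cluster monomials admit affinizations of degree $2$. Then, for some quiver Hecke datum, not necessarily symmetric, there is an exact monoidal functor $\tC_w\to\T$ which is bijective on isomorphism classes of simple objects.
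\end{thm}
\begin{proof}
Duals of affinizations are affinizations, so Theorem~\ref{th:exist} gives a functor $\F$ that preserves simple objects. The restriction of $\psi$ to $A_q(\n(w))$ is injective, and its image generates $K(\T)$ together with the $\psi(D_i)^{-1}$. By Theorem~\ref{th:loc}(iii), $K(\F)$ is bijective.
\end{proof}

\subsection{Lifting isomorphisms}
Let $R'$ be a second symmetric quiver Hecke algebra over $\kk$, with root lattice $\Q'$ and Weyl group element $w'$. For a skew-symmetric form $\cc\colon\Q'\times\Q'\to\Z$, the \emph{regrading} $(\tC'_{w'})^\cc$ is the same abelian category with the product
\[X\otimes^\cc Y=q^{\cc(\wt X,\wt Y)/2}X\otimes Y.\]
This corresponds to a change of grade associator in \cite{KKOP25}. The result is again a tensor category, and Lemma~\ref{lem:shift} holds for it.

\begin{thm}\label{th:equiv}
Let $\T=(\tC'_{w'})^\cc$, and let $\phi\colon K(\tC_w)\to K(\T)$ be an $\A$-algebra isomorphism. Assume that $\phi$ is compatible with an isomorphism $\Q\simeq\Q'$ and sends cluster monomials to classes of simple objects. Then $\phi$ is induced by a monoidal equivalence
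\[\F\colon\tC_w\xrightarrow{\ \sim\ }\T\qquad\text{such that}\quad\F(X_z)\simeq\F(X)_z\ \text{ for all }X.\]
Any two such equivalences are isomorphic as functors. They are isomorphic as monoidal functors after the monoidal structure of one of them is multiplied by a bicharacter $\Q\times\Q\to\kk^\times$.
\end{thm}
\begin{proof}
\emph{Step 1: construction.} Take $\psi$ as in \eqref{eq:psi}, and $\hK_i=(K_i)_z$. This realization is charged by Lemma~\ref{lem:shift}(iii). By Lemma~\ref{lem:shift}(iv), we may choose $g_{i,j}\in\kk^\times(u-v)^{e_{i,j}/2}$ so that \eqref{eq:datum} is the given datum of $R$. Theorems~\ref{th:exist} and~\ref{th:full} give a fully faithful functor $\F$ with $K(\F)=\D\phi\D^{-1}$. Since $\F$ commutes with duals, $K(\F)=\phi$.

\smallskip\noindent
\emph{Step 2: compatibility with the spectral shift.} Let $P=\ang{\nu_1}_{z_1}\circ\cdots\circ\ang{\nu_n}_{z_n}$. The automorphism $x_a\mapsto x_a+t$ of $\kk[t]\otimes R(\beta)$ identifies $P_t$ with $\kk[t]\otimes P$. Under this identification, $z_a$ becomes $z_a-t$, and the morphisms given by the $\varphi_a$ and $\tau_a$ are unchanged.

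By Lemma~\ref{lem:shift}(i) and (iv), $\Psi(P)_t$ is identified with $\kk[t]\otimes\Psi(P)$ in such a way that $z_a$ becomes $z_a-t$ and the $r_{i,j}$ are unchanged. Here we use that $g_{i,j}$ is a polynomial in $u-v$. The operators $\tau_a$ are then unchanged too, since $z_a-z_{a+1}$ is a monomorphism. We obtain isomorphisms $\Psi(P_t)\simeq\Psi(P)_t$ which are monoidal and natural in the projective module $P$. They extend to $R\gmod$ by right exactness, and to $\tC_w$ by Theorem~\ref{th:loc}(ii).

\smallskip\noindent
\emph{Step 3: essential surjectivity.} The functor $\F$ preserves simple objects and $\phi$ is surjective. So the image contains every simple object $S$ of $\T$. By Step 2, it contains all $S_z/z^nS_z$. It is closed under sums, products and subquotients. By \eqref{eq:cover} and Theorem~\ref{th:loc}(iii) for $R'$, the image is all of $\T$.

\smallskip\noindent
\emph{Step 4: uniqueness.} Let $\F'$ be another such equivalence. Then $\F'\Phi$ sends $\ang i_z$ to $\hK_i$, and $\Runi_{\ang i_z,\ang j_{z'}}$ to $g'_{i,j}\Rre_{\hK_i,\hK_j}$ for some polynomial $g'_{i,j}$. For $i=j$, this polynomial has degree $0$. It equals $1$, because the R-matrix is the identity modulo $z-z'$.

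For $i\ne j$, the polynomial $g'_{i,j}$ has degree $e_{i,j}$ and divides $Q_{i,j}$. So $g'_{i,j}=c_{i,j}g_{i,j}$ with $c_{i,j}c_{j,i}=1$. Twisting by a bicharacter $b$ multiplies $c_{i,j}$ by $(b(\al_i,\al_j)/b(\al_j,\al_i))^{\pm1}$, so we can arrange that all $c_{i,j}=1$. Then $\F'\Phi\simeq\F\Phi$ by Proposition~\ref{prop:SW}, and $\F'\simeq\F$ by Theorem~\ref{th:loc}(ii).
\end{proof}

\subsection{Quasi-isomorphisms}
Consider a seed of $K(\tC_w)$, with index set $J$, exchangeable indices $J_{\rm ex}$, and exchange matrix $\tB$ with columns $b_k$. Its normalized monomials satisfy $X^aX^b=q^{L(a,b)/2}X^{a+b}$. Compatibility means that $L(b_k,a)=2a_k$, up to a sign fixed by convention (\cite{BZ,KKKO18}). Taking weights gives an isomorphism
\begin{equation}\label{eq:wt}
\Z^J/\tB\,\Z^{J_{\rm ex}}\xrightarrow{\ \sim\ }\Q.
\end{equation}
Indeed, for the initial seed, the triangular shape of $\tB$ shows that the left side is free of rank $|I|$. The weights of the variables at the first occurrences of the letters form a basis of $\Q$. The property is preserved by mutation. In particular, the rows of $\tB$ span $\Z^{J_{\rm ex}}$.

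Take a seed of $K(\tC_w)$ and a seed of $K(\tC'_{w'})$, and identify their exchangeable indices by a bijection. Following \cite{Fr16}, a \emph{quasi-isomorphism} is given by an isomorphism $\sigma\colon\Z^J\to\Z^{J'}$ such that
\[\sigma\tB=\tB',\qquad(\sigma a)_k=a_k\quad\text{for }k\in J_{\rm ex}.\]
By \eqref{eq:wt}, $\sigma$ induces an isomorphism $\Q\simeq\Q'$. The form $L-\sigma^*L'$ vanishes on the $b_k$, so it descends to a skew-symmetric form $\cc$ on $\Q'$. Then $X^a\mapsto X'^{\sigma a}$ is an isomorphism of quantum tori, when the product on the target is twisted by $\cc$.

This isomorphism sends the mutated variable $X^{-e_k+[b_k]_+}+X^{-e_k+[-b_k]_+}$ to the corresponding mutated variable times a frozen monomial, and the mutated seeds are related in the same way (see \cite{Fr16,KQW}). We thus obtain an algebra isomorphism
\[\phi_\sigma\colon K(\tC_w)\to K\bigl((\tC'_{w'})^\cc\bigr)\]
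which is bijective on cluster monomials. When $(R',w')=(R,w)$, the maps $\phi_\sigma$ form the group $G_w$ of \emph{quasi-automorphisms}.

To \emph{stabilize} $(R,w)$ means to add isolated vertices to the Dynkin diagram and to multiply $w$ by the new simple reflections. Each new vertex adds a frozen variable with a zero row.

\begin{thm}\label{th:quasi}\hfill
\begin{enumerate}[\rm(i)]
\item Every quasi-isomorphism $\phi_\sigma$ is induced by a monoidal equivalence $\tC_w\simeq(\tC'_{w'})^\cc$.
\item There are autoequivalences $\F_g$ of $\tC_w$, for $g\in G_w$, which are monoidal up to regrading, induce $g$, and satisfy $\F_g\F_h\simeq\F_{gh}$.
\item If the exchangeable parts of the quivers of $w$ and $w'$ are mutation equivalent, then, after stabilization, $\tC_w$ is monoidally equivalent to a regrading of $\tC'_{w'}$.
\item After adding $|I|$ isolated vertices, every element of the cluster modular group of the exchangeable quiver is induced by one of the $\F_g$.
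\end{enumerate}
\end{thm}
\begin{proof}
Part (i) is a case of Theorem~\ref{th:equiv}. For (ii), note that $\F_g\F_h$ is a monoidal equivalence onto a regrading which commutes with the spectral shift and induces $gh$. Now apply the uniqueness in Theorem~\ref{th:equiv}.

For (iii), choose seeds with the same principal part $B$, and with frozen parts $P$ and $P'$. The rows of $B$ and $P$ span $\Z^{J_{\rm ex}}$, and so do those of $B$ and $P'$. Hence there are invertible integral row operations
\[\begin{pmatrix}B\\P\\0\end{pmatrix}\longrightarrow\begin{pmatrix}B\\P\\P'\end{pmatrix}\longrightarrow\begin{pmatrix}B\\0\\P'\end{pmatrix}\]
which leave the rows of $B$ unchanged. Their composite is a quasi-isomorphism between the stabilizations, and (i) applies.

An element of the cluster modular group is given by two seeds of $K(\tC_w)$ and an identification of their principal parts. So the same row operations prove (iv).
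\end{proof}

\begin{ex}\label{ex:E8}
Let $w$ be the longest Grassmannian permutation for $\mathrm{Gr}(k,n)$, in type $A_{n-1}$. Its exchange matrix is that of the Grassmannian with one frozen row removed (\cite{GLS08}), and the removed row is an integral combination of the others. So the Grassmannian cluster algebra is quasi-isomorphic to that of the stabilization of type $A_{n-1}\times A_1$. By Theorem~\ref{th:quasi}, the cyclic shift and the braid operators of \cite{Fr20} lift to autoequivalences of this category.

For $\mathrm{Gr}(3,8)$, the exchangeable quiver is mutation equivalent to an orientation of $E_8$ (\cite{Sc}). The square $c^2$ of a Coxeter element of type $E_8$ also has such a quiver. Both seeds have eight frozen variables, and the principal part is invertible over $\Z$, so they are quasi-isomorphic. Hence $\tC_{c^2}$ of type $E_8$ is monoidally equivalent to a regrading of the Grassmannian category of type $A_7\times A_1$.
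\end{ex}

\end{document}
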